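\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[noend]{algorithmic}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newtheorem{corollary}{Corollary}
\newcommand{\mwis}{\mathsf{mwis}}

\begin{document}

\title{Independent Set on Graphs without Long Apples\\ in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{$t$-apple} is a hole of length at least $t$ together with a pendant path on $t$ vertices. For every fixed $t$ we solve {\sc Maximum Weight Independent Set} in time $n^{O(\log^3 n)}$ on graphs with no induced $t$-apple. This covers $P_k$-free graphs [Gartland and Lokshtanov, FOCS'20], graphs with no long hole [Gartland et al., STOC'21] and graphs with no long claw [Gartland et al., STOC'24], which were handled by three different algorithms. For graphs without $t$-apples, to our knowledge only approximation schemes and subexponential time algorithms had been obtained. Equivalently, the problem is solvable in quasi-polynomial time on graphs with no induced subdivision of $F$, for every connected subcubic graph $F$ with at most one vertex of degree three.

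We also prove that every graph with no long theta has a constant number of vertices whose neighborhoods can be deleted to leave an extended strip decomposition with particles of at most half the size. This was known for the much smaller class of graphs with no long claw.
\end{abstract}

\section{Introduction}\label{sec:intro}

A set of vertices is \emph{independent} if it spans no edge. The {\sc Maximum Weight Independent Set} problem ({\sc MWIS}) asks for the largest total weight of such a set in an $n$-vertex graph with weights on its vertices. It is {\sf NP}-hard, already on graphs of maximum degree three~\cite{GJS76}. A long-running program aims to find out which forbidden induced subgraphs make it tractable.

Alekseev~\cite{Ale82} showed that the problem stays hard on $H$-free graphs unless every component of $H$ is a path or a subdivided claw. The remaining cases are conjectured to be polynomial. For connected $H$, published polynomial time algorithms reach as far as the fork~\cite{LM08} and $P_6$~\cite{GKPP22}. The conjecture also holds if an induced biclique is forbidden in addition~\cite{CR26}.

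The first general evidence against hardness came from Gartland and Lokshtanov~\cite{GL20}, who solved {\sc MWIS} on $P_k$-free graphs in time $n^{O(\log^3 n)}$. Pilipczuk, Pilipczuk and Rz\k{a}\.zewski~\cite{PPR21} improved this to $n^{O(\log^2 n)}$. The result was then extended in two incomparable directions. Gartland et al.~\cite{GLPPR21} gave a quasi-polynomial time algorithm for graphs with no long hole, a class that contains all chordal graphs. Gartland et al.~\cite{GLMPPR24} gave an $n^{O(\log^{16}n)}$ time algorithm for graphs with no long claw, a class that contains all line graphs.

The two directions have a natural meeting point. Chordal graphs and claw-free graphs both exclude \emph{apples}, that is, holes with one pendant vertex. Brandst\"adt, Lozin and Mosca~\cite{BLM10} solved {\sc MWIS} on apple-free graphs in polynomial time. Graphs that exclude only the large apples have been studied under further restrictions~\cite{LMP14}. We allow the stem to be long as well. A \emph{$t$-apple} consists of a hole of length at least $t$ and a disjoint path on $t$ vertices, the \emph{stem}, joined by a single edge from an end of the stem to the hole.

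\begin{theorem}\label{thm:main}
For every fixed $t$, {\sc MWIS} can be solved in time $n^{O(\log^3 n)}$ on graphs with no induced $t$-apple.
\end{theorem}

A connected subcubic graph $F$ with at most one vertex of degree three is a path, a cycle, a subdivided claw, or a cycle with a pendant path. In each case every $(2|V(F)|+2)$-apple contains an induced subdivision of $F$. This gives the following form of Theorem~\ref{thm:main}.

\begin{corollary}\label{cor:sub}
Let $F$ be a connected subcubic graph with at most one vertex of degree three. Then {\sc MWIS} can be solved in time $n^{O(\log^3 n)}$ on graphs with no induced subdivision of $F$.
\end{corollary}

Paths, cycles and claws give the classes of~\cite{GL20}, \cite{GLPPR21} and \cite{GLMPPR24}, respectively. For the fourth case we know of no earlier quasi-polynomial time algorithm, even when the stem is a single vertex. Theorem~2 of~\cite{GL20} reduces a disconnected $H$ to its components with $n^{O(\log^3 n)}$ operations and oracle calls. Hence, as a by-product, all $H$-free cases left by Alekseev are solvable in time $n^{O(\log^3 n)}$. The bound in~\cite{GLMPPR24} is $n^{O(\log^{19}n)}$.

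The algorithm works on a larger class. A \emph{$(t,k)$-apple} is defined like a $t$-apple, except that it has $k$ stems, all attached to the same vertex of the hole. A \emph{$t$-theta} consists of two nonadjacent vertices joined by three internally disjoint paths, each with at least $t$ internal vertices, and has no other edges.

\begin{theorem}\label{thm:general}
For all fixed $t$ and $k$, {\sc MWIS} can be solved in time $n^{O(\log^3 n)}$ on graphs with no induced $t$-theta and no induced $(t,k)$-apple.
\end{theorem}

For $k\ge 2$ the condition on thetas cannot simply be dropped, since subcubic graphs contain no $(t,2)$-apple. That condition is used only in the next theorem, whose terms are defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:structure}
For every fixed $t$ there is a polynomial time algorithm that, given a graph $G$ with no induced $t$-theta, finds a set $Z$ of at most $27t+49$ vertices and an extended strip decomposition of $G-N[Z]$ in which every particle has at most $|V(G)|/2$ vertices.
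\end{theorem}

For graphs with no long claw, such a theorem was proved by Majewski et al.~\cite{MMN22} with $|Z|=O(\log n)$ and by Bourneuf et al.~\cite{BMNP25} with $|Z|=O(1)$. For graphs with no long theta, Chudnovsky, Pilipczuk, Pilipczuk and Thomass\'e~\cite{CPPT24} obtained a quasi-polynomial time approximation scheme and a subexponential time algorithm. Czy\.zewska et al.~\cite{CMPRR26} found dominated balanced separators when long thetas are excluded as induced minors. That assumption, unlike ours, rules out line graphs of large walls.

We do not prove the conjectured polynomial bound for $H$-free graphs. Our contribution is to widen the range of classes on which {\sc MWIS} is not {\sf NP}-hard unless ${\sf NP}\subseteq{\sf QP}$.

\paragraph{Methods.}
As in~\cite{CPPT24,MMN22,BMNP25}, we obtain decompositions by applying the three-in-a-tree theorem of Chudnovsky and Seymour~\cite{CS10} to three pendant paths. In graphs with no long claw the tree outcome of that theorem is an immediate contradiction. In our setting it is not. We therefore measure a path by its \emph{rank}, the number of neighborhoods needed to cut it off from the bulk of the graph, in the spirit of the havens of Seymour and Thomas~\cite{ST93}. A first application of three-in-a-tree gives either the decomposition or a subdivided claw whose three branches have high rank. A second application, to those branches, gives either the decomposition or a long theta.

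An exact algorithm cannot afford to delete $N[Z]$. Suppose, however, that we have two sets $Z$ and $Z'$ from Theorem~\ref{thm:structure}, and that no component of the graph meets both $N[Z]$ and $N[Z']$. Then every component inherits one of the two decompositions. This observation comes from work on tree-independence number~\cite{CGHLS25,HS26}, and Chudnovsky and Rz\k{a}\.zewski~\cite{CR26} use it for extended strip decompositions. Those papers exclude bicliques and separate $Z$ from $Z'$ by a set of small independence number. Such a set need not exist here, so we reach the separation by branching, in three phases.

The first phase collects $\Theta(\log n)$ sets $Z_j$ whose neighborhoods overlap little. It is the packing procedure of Gartland and Lokshtanov~\cite{GL20}, with their level sets replaced by exponential weights. The second phase destroys all short paths between some two of these sets, using a bucket potential like that of~\cite{PPR21}. The third phase destroys the long paths between the same two sets. There may be exponentially many of them, so, as in~\cite{CR26}, we keep track only of their first $t$ vertices. With no long claw, no three such segments at one vertex are pairwise anticomplete. This fails in our class. We show instead that some single vertex touches a constant fraction of the segments, since otherwise they can be assembled into an apple.

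\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple. We write $N[X]$ for the set of vertices that lie in $X$ or have a neighbor in $X$, and $N(X)=N[X]\setminus X$. We identify induced subgraphs with their vertex sets. Two sets \emph{touch} if they intersect or are joined by an edge, and are \emph{anticomplete} otherwise. A \emph{hole} is an induced cycle of length at least four. A \emph{subdivided claw} is a tree with exactly three leaves. Its \emph{center} is its vertex of degree three, and its \emph{branches} are the three paths left after deleting the center.

Weights $w(v)$ are nonnegative, and arithmetic on them has unit cost. We write $\mwis(G)$ for the maximum weight of an independent set. Constants hidden by $O(\cdot)$ may depend on $t$ and $k$.

\begin{definition}
An \emph{extended strip decomposition} $(H,\eta)$ of $G$ consists of a graph $H$ and a partition of $V(G)$ into possibly empty sets $\eta(x)$, $\eta(xy)$ and $\eta(xyz)$, indexed by the vertices, edges and triangles of $H$. For every edge $xy$ it also specifies subsets $\eta(xy,x),\eta(xy,y)\subseteq\eta(xy)$. For distinct edges $xy$ and $xz$, every vertex of $\eta(xy,x)$ must be adjacent to every vertex of $\eta(xz,x)$. Every other edge of $G$ must lie inside one part, or join $\eta(xy,x)$ to $\eta(x)$, or join $\eta(xy,x)\cap\eta(xy,y)$ to $\eta(xyz)$.
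\end{definition}

The \emph{particles} of $(H,\eta)$ are the sets
\[
\eta(x),\qquad \eta(xyz),\qquad \eta(xy)\setminus(\eta(xy,x)\cup\eta(xy,y)),\qquad \eta(x)\cup(\eta(xy)\setminus\eta(xy,y)),
\]
together with the \emph{full edge particles} $\eta(x)\cup\eta(y)\cup\eta(xy)\cup\bigcup_{z}\eta(xyz)$. The decomposition is \emph{rigid} if all sets $\eta(xy,x)$ are nonempty and $\eta(x)\neq\emptyset$ for every isolated $x$. A vertex $v$ is \emph{peripheral} if $\eta(xy,x)=\{v\}$ for some $x$ of degree one in $H$. Intersecting all sets with some $C\subseteq V(G)$ gives a decomposition of $G[C]$, whose particles are the old particles intersected with $C$.

We use four published results. The second and third are quoted in the form used in~\cite{MMN22}.

\begin{lemma}[\cite{Gya87,BLM19}]\label{lem:gyarfas}
Given $G$, one can find in polynomial time an induced path $Q$ such that every component of $G-N[Q]$ has at most $|V(G)|/2$ vertices.
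\end{lemma}

\begin{lemma}[\cite{CS10}]\label{lem:tree}
Given a connected graph $G$ and three of its vertices, one can find in polynomial time either an induced tree containing all three, or a rigid extended strip decomposition of $G$ in which all three are peripheral.
\end{lemma}

\begin{lemma}[\cite{CPPT24}]\label{lem:peripheral}
Let $(H,\eta)$ be an extended strip decomposition of $G$. If $P_1,P_2,P_3$ are pairwise anticomplete induced paths, each with a peripheral end, then no particle touches all three.
\end{lemma}

\begin{lemma}[\cite{CPPT24}]\label{lem:matching}
Given an extended strip decomposition $(H,\eta)$ of $G$ and the value $\mwis(G[A])$ for every particle $A$, one can compute $\mwis(G)$ in time polynomial in $|V(G)|+|V(H)|$.
\end{lemma}

\section{Decomposing Graphs without Long Thetas}\label{sec:structure}

In this section we prove Theorem~\ref{thm:structure}. Let $d=27t+49$, and call a vertex set \emph{big} if it has more than $|V(G)|/2$ vertices. Let $\beta(Z)$ denote the big component of $G-N[Z]$, if there is one.

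We first test all sets $Z$ of size at most $d$. If $\beta(Z)$ does not exist for one of them, we return this $Z$ and the decomposition with one isolated vertex of $H$ for each component of $G-N[Z]$. For the rest of the section we may therefore assume that
\begin{equation}\label{eq:haven}
\beta(Z)\text{ exists whenever }|Z|\le d.
\end{equation}
Any two big sets intersect, so $\beta(Z')\subseteq\beta(Z)$ whenever $Z\subseteq Z'$ and $|Z'|\le d$.

\begin{definition}
A \emph{witness} for $S\subseteq V(G)$ is a set $Z$ such that $\beta(Z)$ exists and is anticomplete to $S$. The \emph{rank} $\rho(S)$ is the smallest size of a witness for $S$, and is $\infty$ if there is none.
\end{definition}

Witnesses of size at most $d$ can be found in polynomial time by exhaustive search.

\begin{observation}\label{obs:rank}
Rank is monotone under inclusion, and the following hold.
\begin{enumerate}
\item[(a)] If $|S|\le d$, then $\rho(S)\le |S|$.
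\item[(b)] If $\rho(S)+\rho(S')\le d$, then $\rho(S\cup S')\le\rho(S)+\rho(S')$.
\item[(c)] If $1\le r\le d$, then every path of rank at least $r$ has a prefix of rank exactly $r$.
\end{enumerate}
\end{observation}

\begin{proof}
A witness for a set is a witness for its subsets. For (a), the set $S$ is its own witness. For (b), take the union of two smallest witnesses and use~\eqref{eq:haven}. For (c), take the shortest prefix of rank at least $r$. Without its last vertex it has rank at most $r-1$, so (a) and (b) apply.
\end{proof}

The next lemma will be applied twice.

\begin{lemma}\label{lem:step}
Let $r\ge1$ satisfy $3r+4\le d$. Let $P_1,P_2,P_3$ be pairwise anticomplete induced paths of rank at least $3r+4$, with first vertices $x_1,x_2,x_3$. Let $K$ be a set of at most one vertex, disjoint from the paths and with no neighbor on them other than $x_1,x_2,x_3$. Then one can find in polynomial time either
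\begin{enumerate}
\item[(i)] a set $Z$ and a decomposition as in Theorem~\ref{thm:structure}, or
\item[(ii)] an induced subdivided claw $T$ with leaves $x_1,x_2,x_3$ whose branches have rank at least $r$, such that $K$ is disjoint from $T$ and has no neighbor in $T$ other than the leaves.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_i'$ be a prefix of $P_i$ of rank exactly $r$. Let $Z$ be the union of $K$ and of smallest witnesses for $P_1',P_2',P_3'$. Then $|Z|\le 3r+1$, and $\beta(Z)$ is anticomplete to $K\cup P_1'\cup P_2'\cup P_3'$. Put
\[
\widehat G=G[\beta(Z)\cup P_1\cup P_2\cup P_3].
\]
Since $\rho(P_i)>|Z|$, each $P_i$ touches $\beta(Z)$, so $\widehat G$ is connected. In $\widehat G$ the vertices of $P_i'$ have neighbors only on $P_i$. In particular $x_i$ has degree one. Moreover, $K$ is disjoint from $\widehat G$ and has no neighbor there other than $x_1,x_2,x_3$. Apply Lemma~\ref{lem:tree} to $\widehat G$ and $x_1,x_2,x_3$.

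Suppose it returns a tree. The minimal subtree $T$ containing $x_1,x_2,x_3$ is a subdivided claw with these three leaves. Its center lies in no $P_i'$, because the vertices of $P_i'$ have degree at most two in $\widehat G$. Hence the branch ending in $x_i$ contains $P_i'$, and (ii) holds.

Suppose it returns a rigid decomposition $(H,\eta)$. We claim that no particle is big. Every particle is contained in a full edge particle or equals $\eta(x)$ for an isolated $x$. So if the claim fails, there is a big particle $A$ of one of these two kinds.

In both cases there is a set $Z'$ of at most two vertices with $N_{\widehat G}(A)\subseteq N[Z']$. For an isolated $x$ take $Z'=\emptyset$. For the full edge particle of $xy$, every vertex of $N_{\widehat G}(A)$ lies in some $\eta(xz,x)$ with $z\ne y$ or in some $\eta(yz,y)$ with $z\neq x$. So it suffices to take one vertex of $\eta(xy,x)$ and one of $\eta(xy,y)$.

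The set $B=\beta(Z\cup Z')$ is a connected subset of $\widehat G$. It meets $A$, since both are big, and it avoids $N_{\widehat G}(A)$. Thus $B\subseteq A$. As $|Z\cup Z'|\le 3r+3<\rho(P_i)$, each $P_i$ touches $B$, and hence touches $A$. This contradicts Lemma~\ref{lem:peripheral} and proves the claim.

Now restrict $(H,\eta)$ to $\beta(Z)$, and add an isolated vertex to $H$ for every other component of $G-N[Z]$. None of these components is big, so (i) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
The path $Q$ from Lemma~\ref{lem:gyarfas} touches every big connected set, so $\rho(Q)=\infty$. Let $\ell=9t+16$, so that $d=3\ell+1$.

Let $P_1$ be a prefix of $Q$ of rank $\ell$, and remove $P_1$ and the next vertex from $Q$. What remains has rank at least $\ell$, since otherwise Observation~\ref{obs:rank} would give $\rho(Q)\le 2\ell$. Let $P_2$ be a prefix of the remainder of rank $\ell$. Remove it and the next vertex, and call the rest $P_3$. Then $\rho(P_3)\ge \ell$, since otherwise $\rho(Q)\le 2(\ell+1)+(\ell-1)=d$. The three paths are pairwise anticomplete.

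Apply Lemma~\ref{lem:step} with $K=\emptyset$ and $r=3t+4$, noting that $3r+4=\ell$. In outcome (i) we are done. Otherwise we get an induced subdivided claw with center $c$ whose branches have rank at least $3t+4$.

Apply Lemma~\ref{lem:step} again to these branches, each starting at the neighbor of $c$, with $K=\{c\}$ and $r=t$. In outcome (ii) we would get an induced subdivided claw $T$, not containing $c$, in which $c$ is adjacent exactly to the leaves. By Observation~\ref{obs:rank}(a), each branch of $T$ has at least $t$ vertices. Then $T\cup\{c\}$ would be an induced $t$-theta. So outcome (i) occurs.
\end{proof}

\section{Quasi-Polynomial Time Algorithm for Graphs without Long Apples}\label{sec:alg}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:general}. Increasing $t$ only enlarges the class, so assume $t\ge2$. Let $G$ be an $n$-vertex graph with no induced $t$-theta and no induced $(t,k)$-apple.

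Put $d=27t+49$ and $s=(k+1)t$. By the bipartite Ramsey theorem there is a constant $R$ such that every coloring of the edges of $K_{R,R}$ with $d^2$ colors contains a monochromatic $K_{s,s}$. Set
\[
h=\lceil\log_2 n\rceil+2,\qquad m=16R^3dh,\qquad \delta=\frac1{8tR^4},\qquad \varepsilon=\frac1{4t(k+1)}.
\]

The algorithm maintains a shrinking set $U\subseteq V(G)$ of undecided vertices and builds sets $Z_1,\dots,Z_m$ of size at most $d$. These sets stay fixed even after their vertices leave $U$. All neighborhoods are taken in $G$.

\begin{definition}
The \emph{load} $\lambda(v)$ of a vertex $v$ is the number of indices $j$ such that $Z_j$ has been built and $v\in N[Z_j]$. For $X\subseteq V(G)$ let $\omega(X)=\sum_{v\in X}2^{\lambda(v)}$.
\end{definition}

\begin{definition}
Let $a,b\in V(G)$ be distinct and nonadjacent. An \emph{$a$--$b$ link} is an induced path of $G$ from $a$ to $b$ whose internal vertices lie in $U$. It is \emph{short} if it has at most $t$ internal vertices. The first $t$ internal vertices of an $a$--$b$ link that is not short form an \emph{$a$--$b$ leg}.
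\end{definition}

\begin{definition}
Distinct indices $i,j$ are \emph{compatible} if $Z_i$ and $Z_j$ are anticomplete. Their \emph{bucket} $\mathcal B_{ij}$ is then the set of short links with one end in $Z_i$ and the other in $Z_j$. A compatible pair is \emph{distant} if its bucket is empty. A vertex $v\in U$ \emph{hits} a nonempty bucket if it touches the interiors of at least a $\delta$ fraction of its links. It is \emph{heavy} if, for some $i$, it hits $\mathcal B_{ij}$ for at least $\delta m$ indices $j$.
\end{definition}

To \emph{branch on} $v\in U$ is to split the execution into two copies, which both continue from the same point. In one copy $v$ is \emph{discarded} and $U$ becomes $U\setminus\{v\}$. In the other $v$ is \emph{selected} and $U$ becomes $U\setminus N[v]$. Every copy eventually reports a number, and the algorithm returns the largest.

\medskip
\noindent\textbf{ALG}
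\begin{algorithmic}[1]
\STATE \textbf{Input:} $G$, $w$. \quad \textbf{Output:} $\mwis(G)$.
\STATE \textbf{if} $n\le1$ \textbf{then return} $w(V(G))$
\STATE $U\gets V(G)$
\FOR{$j=1,\dots,m$ \hfill (Phase 1)}
\WHILE{some $v\in U$ has $\omega(N[v]\cap U)\ge\omega(U)/(dm)$}
\STATE branch on $v$
\ENDWHILE
\STATE apply Theorem~\ref{thm:structure} to $G[U]$ to get $Z_j\subseteq U$ and a decomposition $D_j$ of $G[U\setminus N[Z_j]]$
\ENDFOR
\WHILE{there is no distant pair \hfill (Phase 2)}
\STATE branch on a heavy vertex
\ENDWHILE
\STATE fix a distant pair $i,j$
\FOR{each $a\in Z_i$ and $b\in Z_j$ \hfill (Phase 3)}
\WHILE{there is an $a$--$b$ link}
\STATE branch on a vertex of $U$ that touches at least an $\varepsilon$ fraction of the $a$--$b$ legs
\ENDWHILE
\ENDFOR
\FOR{each component $C$ of $G[U]$}
\STATE restrict $D_i$ to $C$ if $C\cap N[Z_i]=\emptyset$, and restrict $D_j$ to $C$ otherwise
\STATE call ALG on every particle, and compute $\mwis(G[C])$ by Lemma~\ref{lem:matching}
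\ENDFOR
\STATE \textbf{report} the weight of the selected vertices plus $\sum_C\mwis(G[C])$
\end{algorithmic}
\medskip

We treat the three phases in order. For each we show that the required vertex exists, and we bound the number of vertices that one copy selects.

\begin{lemma}\label{lem:phase1}
At all times every vertex of $U$ has load at most $h$. At most $dhm$ unordered pairs of distinct indices are not compatible. Each copy selects $O(\log^2 n)$ vertices in Phase~1.
\end{lemma}

\begin{proof}
Initially $\omega(U)=n$. Discarding a vertex does not increase $\omega(U)$, and a selection in Phase~1 multiplies it by at most $1-1/(dm)$. Building $Z_j$ increases $\omega(U)$ by $\omega(N[Z_j]\cap U)$. This is at most $\omega(U)/m$, because the inner loop has ended and $Z_j$ consists of at most $d$ vertices of $U$. Hence we always have
\[
\omega(U)\le n(1+1/m)^m\le en\le 2^h,
\]
which bounds the loads.

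The vertices of $Z_j$ belong to $U$ when $Z_j$ is built. So $Z_j$ touches at most $dh$ earlier sets, which gives the second claim.

If a copy makes $\sigma\ge 1$ selections in Phase~1, then just before the last one we have $1\le\omega(U)\le en(1-1/(dm))^{\sigma-1}$. Thus $\sigma\le 1+dm\ln(en)=O(\log^2n)$.
\end{proof}

\begin{lemma}\label{lem:short}
In Phase~2, if there is no distant pair, then there is a heavy vertex.
\end{lemma}

\begin{proof}
Suppose there is neither. Let $P$ and $P'$ be disjoint sets of size $R$. For every $p\in P\cup P'$ choose $j_p\in\{1,\dots,m\}$ uniformly and independently. For every $(p,q)\in P\times P'$ with $j_p,j_q$ compatible, choose a link $L_{pq}\in\mathcal B_{j_pj_q}$ uniformly and independently, and let $I_{pq}$ be its interior. For the other pairs put $I_{pq}=\emptyset$. In all cases $I_{pq}\subseteq U$ and $|I_{pq}|\le t$. We consider three kinds of bad events.

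\begin{enumerate}
\item For distinct $p,q\in P\cup P'$, the indices $j_p,j_q$ are equal or not compatible. By Lemma~\ref{lem:phase1} this has probability at most $(1+2dh)/m\le 3dh/m$. There are at most $2R^2$ such events.

\item For some $r\notin\{p,q\}$, the set $I_{pq}$ meets $N[Z_{j_r}]$. The index $j_r$ is independent of $I_{pq}$, and loads in $U$ are at most $h$. So this has probability at most $th/m$. There are at most $2R^3$ such events.

\item For $(p,q)\ne(p',q')$, the sets $I_{pq}$ and $I_{p'q'}$ touch. By symmetry assume $q'\ne q$. Condition on $I_{pq}$ and on all indices except $j_{q'}$. A vertex $v\in I_{pq}$ is not heavy, so it hits the bucket of $j_{p'},j_{q'}$ with probability less than $\delta$. If it does not, it touches $I_{p'q'}$ with probability less than $\delta$. So the event has probability at most $2t\delta$. There are at most $R^4$ such events.
\end{enumerate}

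The total probability is at most $8R^3dh/m+2t\delta R^4=3/4$. Fix an outcome with no bad event.

Number the vertices within each $Z_j$, and color $(p,q)$ by the numbers of the two ends of $L_{pq}$. This uses at most $d^2$ colors, so there is a monochromatic $K_{s,s}$. Within it, all links at $p$ have the same end $z_p\in Z_{j_p}$.

The vertices $z_p$ are distinct and pairwise nonadjacent. Each link is an induced path, the interiors are pairwise anticomplete, and $I_{pq}$ is anticomplete to $z_r$ for $r\notin\{p,q\}$. We have thus found an induced subdivision of $K_{s,s}$ in which every edge is subdivided. It contains an induced subdivision of every subgraph of $K_{s,s}$.

Since $s=(k+1)t$, one such subgraph is a cycle of length $2t$ with $k$ paths on $t$ further vertices attached to one of its vertices. Shortening the stems of its subdivision gives an induced $(t,k)$-apple, a contradiction.
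\end{proof}

\begin{lemma}\label{lem:phase2}
Each copy selects $O(\log^2 n)$ vertices in Phase~2.
\end{lemma}

\begin{proof}
While the phase lasts, all buckets are nonempty. Let $\Phi=\sum\ln|\mathcal B_{ij}|$, summed over the unordered compatible pairs. Then $0\le\Phi\le m^2(t+2)\ln(n+1)$, and $\Phi$ never increases.

Selecting a heavy vertex shrinks at least $\delta m$ buckets, each to at most a $1-\delta$ fraction of its size. So it either ends the phase or decreases $\Phi$ by at least $\delta^2m$. The number of selections is therefore $O(m\log n)=O(\log^2 n)$.
\end{proof}

We turn to the long links. Legs are counted without multiplicity, however many links they belong to.

\begin{lemma}\label{lem:long}
Let $a,b$ be distinct and nonadjacent. Suppose there is an $a$--$b$ link but no short one. Then some vertex of $U$ touches at least an $\varepsilon$ fraction of the $a$--$b$ legs.
\end{lemma}

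\begin{proof}
Let $\tau(S)$ be the fraction of legs that touch $S$. This function is subadditive. Suppose that $\tau(\{v\})<\varepsilon$ for all $v\in U$. Then $\tau(Q)<t\varepsilon\le 1/8$ for every leg $Q$. Every link is induced and has more than $t$ internal vertices, so $\tau(\{b\})=0$.

For each leg $Q$ fix a link that begins with $a$ and $Q$. Let the \emph{tail} $T(Q)$ be the rest of this link, including $b$. The tail is anticomplete to $a$, and the last vertex of $Q$ is the only vertex of $Q$ with a neighbor in it. We first find a hole $C$ through $a$ such that
\begin{equation}\label{eq:hole}
|C|\ge t\qquad\text{and}\qquad\tau(C\setminus\{a\})<\tfrac12+2t\varepsilon.
\end{equation}

\emph{Case 1: some leg $Q$ has $\tau(T(Q))\ge1/4$.} Let $T'$ be the shortest prefix of $T(Q)$ with $\tau(T')\ge1/4$. Then $\tau(T')<1/4+\varepsilon$. Since $\tau(Q)<1/4$, some leg $Q'$ touches $T'$ but not $Q$.

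Let $u$ be the first vertex of $T'$ that touches $Q'$. The vertex before $u$ on the link does not touch $Q'$, so $u\notin Q'$. Let $u'$ be the neighbor of $u$ on $Q'$ that is closest to $a$ along $Q'$. Go from $a$ along $Q$ and $T'$ to $u$, step to $u'$, and return to $a$ along $Q'$. This is a hole of length at least $t+3$. Apart from $a$ it lies in $Q\cup T'\cup Q'$, so~\eqref{eq:hole} holds.

\emph{Case 2: every leg $Q$ has $\tau(T(Q))<1/4$.} Choose legs $Q,Q'$ uniformly and independently. The probability that $Q'$ touches $Q\cup T(Q)$, or that $Q$ touches $T(Q')$, is less than $1/8+1/4+1/4$. Fix $Q,Q'$ for which neither happens.

The set $W=T(Q)\cup T(Q')$ is connected, since both tails contain $b$. It is anticomplete to $a$ and disjoint from $Q\cup Q'$. Its neighbors in $Q\cup Q'$ are exactly the last vertices of the two legs. Join these two vertices by a shortest path through $W$. Together with $a$, $Q$ and $Q'$ this path forms a hole that satisfies~\eqref{eq:hole}.

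In both cases we now choose legs $S_1,\dots,S_k$ one at a time, each anticomplete to $C\setminus\{a\}$ and to the earlier ones. At every step the fraction of excluded legs is less than
\[
\tfrac12+2t\varepsilon+(k-1)t\varepsilon=\tfrac34,
\]
so a choice exists. Then $C\cup S_1\cup\dots\cup S_k$ is an induced $(t,k)$-apple with its stems attached at $a$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:phase3}
The vertex required in Phase~3 always exists, and each copy selects $O(\log n)$ vertices in this phase. Afterwards no component of $G[U]$ meets both $N[Z_i]$ and $N[Z_j]$.
\end{lemma}

\begin{proof}
Shrinking $U$ creates no new links and no new legs. Hence the pair $i,j$ stays distant, and Lemma~\ref{lem:long} provides the vertex.

There are at most $d^2$ pairs $(a,b)$, each with at most $n^t$ legs. A selection destroys at least an $\varepsilon$ fraction of the legs of the current pair. This gives the bound on selections.

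Suppose that afterwards some component $C$ meets both $N[a]$ and $N[b]$, where $a\in Z_i$ and $b\in Z_j$. Then a shortest path from $a$ to $b$ in $G[C\cup\{a,b\}]$ is a link. But the loop for $(a,b)$ ended with no link left.
\end{proof}

We can now prove the two algorithmic theorems.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Lemmas~\ref{lem:short} and~\ref{lem:phase3}, every branching step can be carried out. By Lemma~\ref{lem:phase3}, each final component $C$ avoids $N[Z_i]$ or $N[Z_j]$. As $U$ only shrinks, $C$ is contained in the graph decomposed by $D_i$ or $D_j$, respectively. The restricted decomposition has polynomially many particles, each with at most $n/2$ vertices. These particles induce graphs in the same class. Correctness follows by induction on $n$ from Lemma~\ref{lem:matching} and the identity
\[
\mwis(G[U])=\max\bigl\{\mwis(G[U\setminus\{v\}]),\; w(v)+\mwis(G[U\setminus N[v]])\bigr\}.
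\]

Apart from recursive calls, each copy takes polynomial time. Short links can be listed by brute force. To list the $a$--$b$ legs, consider every induced path $a,q_1,\dots,q_t$ with $q_1,\dots,q_t\in U\setminus N[b]$. It gives a leg exactly when $q_t$ and $b$ lie in one component of the graph induced by
\[
\bigl(U\setminus N[\{a,q_1,\dots,q_{t-1}\}]\bigr)\cup\{q_t,b\}.
\]

Every branching step shrinks $U$, so a copy branches at most $n$ times. By Lemmas~\ref{lem:phase1}, \ref{lem:phase2} and~\ref{lem:phase3}, it selects $O(\log^2n)$ times. A copy is determined by the steps at which it selects, so there are $n^{O(\log^2n)}$ copies. The worst-case running time $f(n)$ on graphs with at most $n$ vertices therefore satisfies
\[
f(n)\le n^{O(\log^2n)}\cdot f(\lfloor n/2\rfloor),
\]
which gives $f(n)=n^{O(\log^3n)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every $(t+1,1)$-apple contains an induced $t$-apple. So does every $(t+1)$-theta: two of its paths form the hole, and the first $t$ internal vertices of the third form the stem. Apply Theorem~\ref{thm:general} with parameters $t+1$ and $k=1$.
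\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that a single branching algorithm handles long paths, long holes, long claws and long apples, within the $n^{O(\log^3n)}$ bound first obtained for paths. Whether any of these families admits a polynomial time algorithm for all $t$ is not settled here.

Two further questions arise from the proof. The first is whether apples can be dropped from Theorem~\ref{thm:general}, so that only long thetas are excluded. Theorem~\ref{thm:structure} already holds in that generality. So does Lemma~\ref{lem:short} for a suitable $s$, since a large subdivided biclique contains a long theta. Only Lemma~\ref{lem:long} would need a replacement.

The second is whether Corollary~\ref{cor:sub} extends to disconnected $F$ in which every component has at most one vertex of degree three. The reduction of~\cite{GL20} covers forests. It does not cover components with a cycle, whose subdivisions have unbounded size.

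\end{document}
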